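\documentclass{amsart}

\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcorollary}[mtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[Homoclinic tangencies of maximal order for H\'enon maps]{Density of generic homoclinic tangencies of maximal order for H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, in the $d$-parameter family of real H\'enon maps of degree $d\geq 2$, every homoclinic tangency at which homoclinic points are created or destroyed is accumulated by generically unfolding homoclinic tangencies of order $d$.
No higher order can unfold generically, and no condition on the Jacobian is needed.
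In the classical family, Kiriki and Soma found generic cubic tangencies accumulating at $(a,b)=(-2,0)$.
We determine the closure of the set of all parameters with such a tangency.
It is the closure of its interior and meets every line $b=b_0\neq 0$.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

A homoclinic tangency of order $n$ is a bifurcation of codimension $n$, where order one means quadratic and order two means cubic.
Gonchenko, Turaev and Shilnikov \cite{GTS} showed that a surface diffeomorphism with a homoclinic tangency can be perturbed so as to have tangencies of arbitrarily high order.
Their perturbations range over an infinite-dimensional space.
For a prescribed finite-parameter family, it remains to find out which orders occur, and where.

We answer both questions for generically unfolding tangencies of the \emph{H\'enon maps of degree} $d\geq 2$,
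$$
\varphi_\tau(x,y)=(y,\,P_a(y)-bx),\qquad P_a(y)=\pm y^d+a_{d-2}y^{d-2}+\dots+a_0 .
$$
The sign is fixed, and $\tau=(a,b)$ ranges over $\mathcal P_d=\mathbb R^{d-1}\times(\mathbb R\setminus\{0\})$.
For $d=2$ this is the classical family $(x,y)\mapsto(y,a-bx+y^2)$.
Kiriki and Soma \cite{KS} proved that it has a generically unfolding cubic homoclinic tangency at some parameters with $b>0$ arbitrarily close to $(-2,0)$.

Call a tangency of $\varphi_{\tau_0}$ \emph{active} if homoclinic points are created or destroyed there.
Precisely, every neighborhood of $\tau_0$ must contain two parameters at which the two tangent arcs have only transverse intersections, in different numbers.
An active tangency may have any order and may split with zero speed.

\begin{mtheorem}\label{main}
Let $d\geq 2$, and suppose that $\varphi_{\tau_0}$ has an active homoclinic tangency associated with a saddle periodic point $p$.
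Then, for some $\tau^*=(a^*,b^*)$ arbitrarily close to $\tau_0$, the map $\varphi_{\tau^*}$ has a homoclinic tangency of order $d$, associated with the continuation of $p$, which unfolds generically with respect to $\{\varphi_\tau\}$.

More generally, given positive integers with $n_1+\dots+n_s\leq d$, one can choose $\tau^*$ so that $|b^*|\neq 1$ and the continuation of $p$ has homoclinic tangencies of orders $n_1,\dots,n_s$ which unfold independently.
The type, I or II, of each cubic tangency among them can be prescribed.
\end{mtheorem}

The terms are defined in Section \ref{S_1}.
The inequality $n_1+\dots+n_s\leq d$ is necessary, since there are only $d$ parameters.
Moreover, every generically unfolding tangency is active, so the theorem determines exactly where such tangencies accumulate.
Let $\mathcal T_n\subset\mathcal P_d$ be the set of parameters with a generically unfolding homoclinic tangency of order $n$.
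Let $\mathcal B_d$ be the closure in $\mathcal P_d$ of the set of parameters with an active homoclinic tangency.

\begin{mcorollary}\label{cor}
The following hold for every $d\geq 2$.
\begin{enumerate}[\rm (i)]
\item $\mathrm{Cl}(\mathcal T_n)=\mathcal B_d$ for $1\leq n\leq d$, and $\mathcal T_n=\emptyset$ for $n>d$.
\item $\mathcal B_d$ is the closure of its interior.
\item $\mathcal B_d$ meets the hyperplane $b=b_0$ for every $b_0\neq 0$.
The set $\mathcal B_2$ contains the whole boundary of the horseshoe locus.
\end{enumerate}
\end{mcorollary}

For $b>0$, the boundary of the horseshoe locus is a curve of active homoclinic tangencies of the fixed point considered in \cite{KS}, and this curve ends at $(-2,0)$.
Thus Theorem \ref{main} contains the main theorem of \cite{KS}.
Together with \cite[Theorem 2.6]{KS}, it also gives persistent antimonotonic tangencies, and a positive measure set of parameters with cubic polynomial-like strange attractors, near every point of $\mathcal B_2$ with $|b|<1$.

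Kiriki and Soma asked whether the classical family has homoclinic tangencies of every order.
Theorem \ref{main} gives every order once the degree may grow, and it does so in the least degree that allows a generic unfolding.
It does not decide whether the quadratic family contains a tangency of order at least three, whose unfolding would necessarily be non-generic.
That question remains open.
Nor do we know whether H\'enon maps can have inactive tangencies, such as two arcs which touch and then retreat.

Several earlier results are close to ours.
Secondary tangencies in the strongly dissipative H\'enon family were studied by Benedicks, Martens and Palmisano \cite{BMP}.
Berger and Biebler \cite{BB} constructed real polynomial automorphisms unfolding five independent quadratic tangencies.
Dujardin \cite{D} produced new bifurcations along hypersurfaces of tangency for complex H\'enon maps.
He suggested that a dense subset of the bifurcation locus should carry as many independent tangencies as there are parameters.
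The case $n_1=\dots=n_d=1$ of Theorem \ref{main} is a real counterpart of that statement.
For recent work on tangencies of high order, see Mints and Turaev \cite{MT} in arbitrary dimension and Garrido and Mart\'in \cite{GM} in celestial mechanics.

The proof uses three known local mechanisms.
The first is the creation of tangencies by varying a modulus of stability, which goes back to Gavrilov and Shilnikov \cite{GS}, see also Palis \cite{P}.
The second is the merging of two tangencies into one of higher order \cite[Lemma 5]{GTS}, on which \cite{KS} also rests.
The third is Takens' method \cite{T2} for lowering the order of a tangency.
We prove each in the form that we need.
The global ingredient is Proposition \ref{P_moduli}, according to which the moduli of \emph{any} $d$ saddles with distinct periods are local coordinates at almost every parameter.
We deduce it from results of Gorbovickis \cite{G} on polynomials in one variable.
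It replaces the explicit estimates near $(-2,0)$ used in \cite{KS}.

Section \ref{S_1} contains definitions and standard facts.
Section \ref{S_2} treats the first two mechanisms.
Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{S_3}, with an outline in Subsection \ref{SS_outline}.

\section{Generically unfolding and active tangencies}\label{S_1}

All families of diffeomorphisms below are real analytic in the point and in the parameter $\tau\in\mathbb R^d$.
Some auxiliary charts are only $C^r$, with $r$ large.

\subsection{Generically unfolding tangencies of any order}

Let $U_\tau\subset W^u(p_\tau)$ and $S_\tau\subset W^s(p_\tau)$ be continuations of short arcs which are tangent for $\tau=\tau_0$.
Parametrize one arc by a compact interval $I$, and evaluate on it a submersion whose zero set is the other arc.
The result $g(x,\tau)$ is called a \emph{splitting function}.
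Near the tangency it is unique up to a non-vanishing factor and a change of the variable $x$, both of which may depend on $\tau$.

The tangency has \emph{order} $n$, and \emph{multiplicity} $n+1$, if it corresponds to a zero $x_0$ of $g(\cdot,\tau_0)$ of multiplicity $n+1$.
Let $x_0(\tau)$ be the zero of $\partial_x^ng(\cdot,\tau)$ near $x_0$.
Then
\begin{equation}\label{e_taylor}
g(x_0(\tau)+\xi,\tau)=\sum_{j=0}^{n-1}\mu_j(\tau)\xi^j+A(\xi,\tau)\xi^{n+1},\qquad A(0,\tau_0)\neq0 .
\end{equation}
We call $\mu_0,\dots,\mu_{n-1}$ the \emph{splitting coefficients}.
At $\tau_0$ they vanish, and their differentials are the covectors $d_\tau\partial_x^jg(x_0,\tau_0)/j!$.
By the Leibniz and chain rules, the span of these $n$ covectors does not depend on the choice of $g$.

\begin{definition}
Finitely many tangencies at $\tau_0$ \emph{unfold independently} if the differentials of all their splitting coefficients are linearly independent at $\tau_0$.
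The submanifold on which all these coefficients vanish is their \emph{locus}.
A single tangency with this property \emph{unfolds generically}.
\end{definition}

The tangencies persist with the same orders along their locus.
For $n=1,2$, generic unfolding has the same meaning as in \cite{KS}.

Orient $W^u(p)$ and $W^s(p)$.
At a transverse homoclinic point, or at a tangency of odd multiplicity, the two curves cross.
The \emph{index} of the point is $+1$ if they cross in the same sense as at $p$, and $-1$ otherwise.
A cubic tangency is of \emph{type I} if its index is $-1$, and of \emph{type II} otherwise.
This is equivalent to \cite[Definition 2.2]{KS}.

\subsection{Active tangencies}

Shrink $I$ so that $x_0$ is the only zero of $g(\cdot,\tau_0)$ and $\partial_x^{n+1}g(\cdot,\tau_0)$ does not vanish on $I$.

\begin{definition}
The tangency is \emph{active} if every neighborhood of $\tau_0$ contains two parameters at which all zeros of $g$ in $I$ are simple and their numbers differ.
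It \emph{opens} if every neighborhood of $\tau_0$ contains a parameter at which $g$ changes sign at least twice on $I$.
\end{definition}

The two numbers in this definition have the same parity, so the larger one is at least two.
In particular an active tangency opens.

\begin{lemma}\label{L_active}
A generically unfolding tangency is active.
\end{lemma}
\begin{proof}
The coefficients in (\ref{e_taylor}) can be given arbitrary small values.
If $\mu_0$ has the sign of $A$ and the others vanish, then $g$ has at most one zero, which is simple.
Next take a polynomial $X^{n+1}+\sum_{j<n}M_jX^j$ with $n+1$ simple real roots, and put $\mu_j=A(0,\tau_0)\delta^{n+1-j}M_j$.
The substitution $\xi=\delta X$ shows that $g$ has $n+1$ simple zeros for small $\delta>0$.
By Rolle's theorem it has no others.
\end{proof}

\begin{lemma}\label{L_jump}
Let $g$ be an analytic splitting function which has no zero on $\partial I$ along a path of parameters, and let $N(\tau)$ be its number of sign changes on $I$.
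Suppose that $N>m$ at the beginning of the path and $N\leq m$ at its end.
Then the path has a first point with $N\leq m$, and at this point there is a tangency which opens.
\end{lemma}
\begin{proof}
The first point $\tau_1$ exists because $N$ is lower semicontinuous.
Each of the finitely many zeros of $g(\cdot,\tau_1)$ contributes $0$ or $1$ to $N(\tau_1)$.
Near one of them, the number of sign changes is larger along a sequence of parameters tending to $\tau_1$.
By parity this number is at least two, so the zero is a tangency which opens.
\end{proof}

\subsection{Coordinates near a saddle}

Let $q_\tau$ be a saddle fixed point of $F=F_\tau$ with eigenvalues $0<|\lambda|<1<|\gamma|$.
Its \emph{modulus} is
$$\theta(\tau)=-\frac{\log|\lambda|}{\log|\gamma|}.$$
It does not change when $F$ is replaced by an iterate, so it is defined for periodic saddles too.
We use the following standard facts for $\tau$ near $\tau_0$.

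\begin{enumerate}[(F1)]
\item \emph{Cross form.}
There are analytic coordinates in which $W^s_{\mathrm{loc}}(q)$ is the $x$-axis and $W^u_{\mathrm{loc}}(q)$ is the $y$-axis.
Extend them to a small complex bidisc and to complex $\tau$.
For each $k\geq1$ and each $(x,y)$, there is a unique orbit segment in the bidisc of the form
$$F^k\bigl(x,\beta_k(x,y,\tau)\bigr)=\bigl(\alpha_k(x,y,\tau),y\bigr).$$
The functions $\alpha_k,\beta_k$ are holomorphic, real at real points, and $O(\rho^{-k})$ for some $\rho>1$.
They do not vanish where $xy\neq0$, and $\partial_y\beta_k\neq0$.

\item \emph{Inclination Lemma.}
Two periodic saddles are \emph{related} if the unstable manifold of each meets the stable manifold of the other transversely at some point.
If $q'$ is related to $q$, then every continuation of compact arcs in $W^u(q)$ is a limit of continuations of arcs in $W^u(q')$, and likewise for stable manifolds.
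By (F1) and Cauchy's estimates, all derivatives converge, including those in $\tau$.

\item \emph{Linearization} \cite{T1,IY}.
For each $r$ and each compact $J\subset(0,\infty)$ there is a finite set $E\subset\mathbb Q$ with the following property.
If $\theta(\tau_0)\in J\setminus E$, then $F(x,y)=(\lambda x,\gamma y)$ in suitable coordinates which are $C^r$ jointly in the point and in $\tau$.
We then call $q$ \emph{$C^r$ linearizable} at $\tau_0$.
By iteration, the chart extends to a neighborhood of $W^s_{\mathrm{loc}}(q)\cup W^u_{\mathrm{loc}}(q)$.
\end{enumerate}

\begin{lemma}\label{L_transfer}
Suppose that some homoclinic tangencies unfold independently at $\tau_0$, with locus $\mathcal L$.
Any of them which is associated with a saddle related to $q'$ can be replaced by a homoclinic tangency of $q'$ of the same order.
The new collection unfolds independently at a parameter arbitrarily near $\tau_0$, and its locus is arbitrarily $C^1$ close to $\mathcal L$.
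\end{lemma}
\begin{proof}
Let $g_i$ be the splitting functions and $n_i$ the orders.
Independence means that the equations $\partial_x^jg_i(x_i,\tau)=0$, $0\leq j\leq n_i$, have maximal rank in the unknowns $x_i$ and $\tau$.
By (F2), the replacement changes these equations by an arbitrarily $C^1$ small amount.
\end{proof}

\section{Creating and merging tangencies}\label{S_2}

In this section $q$ is a saddle fixed point of $F$ which is $C^{2d+4}$ linearizable at $\tau_0$, and we work in the linearizing chart.
The eigenvalues depend on $\tau$.
Note that $\lambda^k$ and $\gamma^{-k}$ tend to zero exponentially together with their derivatives.

\subsection{A new tangency from a varying modulus}

\begin{lemma}\label{L_create}
Suppose that $\gamma<0$ and that $q$ has a transverse homoclinic point.
Consider quadratic tangencies which unfold independently at $\tau_0$, with locus $\mathcal L$, and suppose that one of them is homoclinic to $q$.
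Assume that $d\theta$ does not vanish on $T_{\tau_0}\mathcal L$.
Then, at points of $\mathcal L$ arbitrarily near $\tau_0$, there is a further quadratic homoclinic tangency of $q$ such that the enlarged collection unfolds independently.
\end{lemma}
\begin{proof}
Let $T=(T_1,T_2)$ be the iterate of $F$ which carries a point $(0,y_0)$ of the tangent orbit to a point $(x_0,0)$.
Then $T_2(0,y,\tau)$ is a splitting function, and its critical value $\mu(\tau)$ vanishes on $\mathcal L$.
Since $\partial_yT_2=0$ at the tangency, we have $\partial_xT_2\neq0$ there.

The transverse homoclinic orbit provides an arc $x=\phi(y,\tau)$ of $W^u(q)$ and an arc $y=\psi(x,\tau)$ of $W^s(q)$, with $\phi(0,\tau_0)\neq0$ and $\psi(0,\tau_0)\neq0$.
Their images under $F^m$ and $F^{-k}$ respectively are
$$x=s\,\phi(s'y,\tau),\qquad y=u\,\psi(u'x,\tau),$$
where
\begin{equation}\label{e_subst}
(s,s',u,u')=(\lambda^m,\gamma^{-m},\gamma^{-k},\lambda^k).
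\end{equation}
For the moment regard $s,s',u,u'$ as independent small variables.
A splitting function for the $T$-image of the first arc and the second arc is
$$y\mapsto T_2(z,\tau)-u\,\psi\bigl(u'T_1(z,\tau),\tau\bigr),\qquad z=(s\,\phi(s'y,\tau),y).$$
It has a non-degenerate critical point near $y_0$.
The critical value equals $\mu(\tau)$ when $s=u=0$, so it can be written as
$$\mu(\tau)+sA-uB$$
with $C^1$ functions $A,B$ of $(\tau,s,s',u,u')$.
At $(\tau_0,0,0,0,0)$ we have $A=\partial_xT_2\cdot\phi(0,\tau_0)\neq0$ and $B=\psi(0,\tau_0)\neq0$.

Now substitute (\ref{e_subst}) and let $m,k\to\infty$ with $k/m\to\theta(\tau_0)$.
Take $m$ even.
Since $\gamma<0$, we can choose the parity of $k$ so that $sA$ and $uB$ have the same sign.
On $\mathcal L$ the critical value is then $uB(e^h-1)$, where
$$h=m\log|\lambda|+k\log|\gamma|+\log|A/B| .$$
The last term is $C^1$ bounded as a function of $\tau$.
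Hence $h/(m\log|\gamma|)$ converges to $\theta(\tau_0)-\theta$ in the $C^1$ topology on $\mathcal L$.
The limit has a regular zero at $\tau_0$.
So, for large $m$, the critical value restricted to $\mathcal L$ has a regular zero near $\tau_0$.
This zero is a quadratic tangency whose splitting coefficient has non-zero differential along $\mathcal L$, which is the required independence.
\end{proof}

\subsection{Raising the order}

The next lemma is a version of \cite[Lemma 5]{GTS} which keeps track of the unfolding and of the other tangencies.
Compare \cite[Lemma 2.1]{KS} for $n=1$, and \cite[Section 5]{MT}.

\begin{lemma}\label{L_merge}
Consider tangencies which unfold independently at $\tau_0$.
Suppose that two of them are homoclinic to $q$ and have orders $n$ and $1$.
Then, at a parameter arbitrarily near $\tau_0$, these two can be replaced by one homoclinic tangency of $q$ of order $n+1$, so that the others persist and the new collection unfolds independently.
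\end{lemma}
\begin{proof}
Note that $n\leq d-1$.
Place the first tangency on the $x$-axis and the second on the $y$-axis.
By (\ref{e_taylor}) we obtain an arc $y=G(x,\tau)$ of $W^u(q)$ and an arc $x=H(y,\tau)$ of $W^s(q)$ with
\begin{align*}
G(x_0(\tau)+\xi,\tau)&=\sum_{j<n}\mu_j\xi^j+A(\xi,\tau)\xi^{n+1},\\
H(y_0(\tau)+\eta,\tau)&=\nu+B(\eta,\tau)\eta^2 .
\end{align*}
The functions $A,B$ are $C^{n+3}$, and $A_0=A(0,\tau)$, $B_0=B(0,\tau)$ are non-zero.
Choose coordinates $(\mu_0,\dots,\mu_{n-1},\nu,w)$ centered at $\tau_0$ such that the splitting coefficients of the other tangencies are among the components of $w$.
We work on the slice $w=0$.

The $F^{-k}$-image of the second arc is parametrized by $(\lambda^{-k}H(y,\tau),\gamma^{-k}y)$.
Its splitting function with the first arc is
$$g_k(y,\tau)=G(\lambda^{-k}H(y,\tau),\tau)-\gamma^{-k}y .$$
Define real functions $\kappa,\delta$ of $\tau$ by
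$$\kappa^{2n+1}=\frac{\lambda^k\gamma^{-2k}}{A_0^2B_0},\qquad
\delta^{2n+1}=\frac{\lambda^{(n+1)k}\gamma^{-k}}{A_0B_0^{n+1}} .$$
They tend to zero in $C^1$, and they satisfy $\lambda^k\kappa=B_0\delta^2$ and $\gamma^{-k}\delta=A_0\kappa^{n+1}$.
Introduce parameters $M=(M_0,\dots,M_{n-1})$ and $V$, ranging over a large fixed ball, by
\begin{gather*}
\nu=\lambda^k(x_0+\kappa V),\qquad \mu_0=\gamma^{-k}y_0+A_0\kappa^{n+1}M_0,\\
\mu_j=A_0\kappa^{n+1-j}M_j\quad(1\leq j<n).
\end{gather*}
The right-hand sides tend to zero in $C^1$ as functions of $(\tau,M,V)$.
Hence for large $k$ these equations determine $\tau=\tau_k(M,V)$ in the slice, and $\tau_k$ tends in $C^1$ to the constant $\tau_0$.

Put $y=y_0+\delta Y$.
Then $\lambda^{-k}H=x_0+\kappa X$ with $X=V+Y^2B(\delta Y,\tau)/B_0$, and
$$\frac{g_k}{A_0\kappa^{n+1}}=\sum_{j<n}M_jX^j+\frac{A(\kappa X,\tau)}{A_0}X^{n+1}-Y .$$
This function tends to
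$$\tilde g(Y,M,V)=Q_M(V+Y^2)-Y,\qquad Q_M(X)=X^{n+1}+\sum_{j<n}M_jX^j .$$
The function and its $Y$-derivatives up to order $n+1$ converge in $C^1$ on compact sets of $(Y,M,V)$.

We claim that $\tilde g$ has a generically unfolding zero of multiplicity $n+2$.
On a half-line $\sigma Y>0$, $\sigma=\pm1$, use $X=V+Y^2$ as the variable.
Then $\tilde g=Q_M(X)-R(X-V)$, where $R(t)=\sigma\sqrt t$.
No derivative of $R$ vanishes for $t>0$.
Choose $\sigma$ and $t_*>0$ with $R^{(n+1)}(t_*)=(n+1)!$, and set
$$X_*=\frac{R^{(n)}(t_*)}{(n+1)!},\qquad V_*=X_*-t_* .$$
The Taylor polynomial of degree $n+1$ of $R(X-V_*)$ at $X_*$ is monic and has no term in $X^n$.
So it equals $Q_{M_*}$ for some $M_*$.
At $(M_*,V_*)$ the zero $X_*$ has multiplicity exactly $n+2$, because $R^{(n+2)}(t_*)\neq0$.
The derivatives with respect to the parameters are $1,X,\dots,X^{n-1}$ and $R'(X-V_*)$.
Their $n$-jets at $X_*$ are linearly independent, because $R^{(n+1)}(t_*)\neq0$.
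This proves the claim.

The claim says that the $n+2$ equations $\partial_Y^j\tilde g=0$, $0\leq j\leq n+1$, have a non-degenerate solution $(Y,M,V)$.
Such a solution persists for large $k$.
It gives a tangency of order $n+1$ which unfolds generically within the slice $w=0$.
The other splitting coefficients vanish on this slice, so the whole collection unfolds independently.
\end{proof}

\section{Tangencies of maximal order in the H\'enon family}\label{S_3}

\subsection{Moduli of saddles of H\'enon maps}

We need two results of Gorbovickis \cite[Lemma 1.5 and Theorem 1.6]{G} on monic centered complex polynomials $P_a$ of degree $d\geq2$.
A cycle is \emph{simple} if its multiplier is not $1$.
\begin{enumerate}[(G1)]
\item Fix a list of minimal periods.
Any two polynomials, each marked with distinct simple cycles of these periods, are joined by a path along which the first marking continues analytically to the second.
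\item For any $d-1$ distinct simple cycles, the Jacobian determinant of their multipliers with respect to $a$ does not vanish identically.
\end{enumerate}

\begin{proposition}\label{P_moduli}
Let $q_1,\dots,q_d$ be saddles of $\varphi_\tau$ with distinct minimal periods $m_1,\dots,m_d$, continued over a ball $\mathcal U\subset\mathcal P_d$, and let $\theta_1,\dots,\theta_d$ be their moduli.
Then the analytic function $\det(\partial\theta_j/\partial\tau)$ does not vanish identically on $\mathcal U$.
\end{proposition}
\begin{proof}
Put $L=\log|b|$ and $\chi_j=\log|\gamma_j|$, where $\gamma_j$ is the unstable eigenvalue of $\varphi_\tau^{m_j}$ at $q_j$.
The product of the two eigenvalues is $b^{m_j}$, so $\theta_j=1-m_jL/\chi_j$.
If the proposition fails, then the Jacobian determinant of the functions $\chi_j/L$ vanishes identically.
Equivalently,
\begin{equation}\label{e_W}
\det\begin{pmatrix}L&0&1/b\\ \chi_1&\partial_a\chi_1&\partial_b\chi_1\\ \vdots&\vdots&\vdots\\ \chi_d&\partial_a\chi_d&\partial_b\chi_d\end{pmatrix}\equiv0 .
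\end{equation}
Regard $L$ and $\chi_j$ as branches of $\log(\pm b)$ and $\log(\pm\gamma_j)$.
We continue (\ref{e_W}) to complex parameters.
After a complex rescaling, which changes $a$ linearly, we may assume that $P_a$ is monic.

The orbit of $q_j$ is a solution of
\begin{equation}\label{e_per}
y_{i+1}+by_{i-1}=P_a(y_i),\qquad i\in\mathbb Z/m_j\mathbb Z .
\end{equation}
These equations also make sense for $b=0$.
Consider the complex algebraic set of all $\tau$ together with a solution of (\ref{e_per}) for each $j$.
Let $\mathcal X$ be its irreducible component containing our $d$ continuations.
Since $d\geq2$, the solutions are bounded when $\tau$ is bounded.
Thus the projection $\mathcal X\to\mathbb C^d$ is proper.
Its image contains an open set, so it is onto.

Choose $a_*$ such that all cycles of $P_{a_*}$ are repelling, and a point $z_*\in\mathcal X$ above $(a_*,0)$.
By the Implicit Function Theorem, $\mathcal X$ is a graph over the parameter space near $z_*$.
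At $z_*$ the $j$-th sequence is a cycle of $P_{a_*}$.
Its minimal period is $m_j$, since invariance under a shift at $z_*$ would, by uniqueness, hold near $z_*$ and hence on all of $\mathcal X$.
Let $\sigma_j(a)$ be the multiplier of the continuation of this cycle.
Near $z_*$ the two eigenvalues of the $j$-th orbit are $\tilde\gamma_j$ and $b^{m_j}/\tilde\gamma_j$, where $\tilde\gamma_j$ is holomorphic and $\tilde\gamma_j(a,0)=\sigma_j(a)\neq0$.

The complement of a proper subvariety of $\mathcal X$ is connected.
So (\ref{e_W}) continues to points near $z_*$ with $b\neq0$.
There $\chi_j$ becomes either $\ell_j$ or $m_jL-\ell_j$, where $\ell_j$ is a branch of $\log\tilde\gamma_j$ plus a constant.
By row operations, (\ref{e_W}) holds with $\ell_j$ in place of $\chi_j$.
Multiply the first row by $b$ and let $b\to0$ along a ray.
Since $bL\to0$, we get $\det(\ell_j,\partial_a\ell_j)_{1\leq j\leq d}=0$ on $b=0$.
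That is,
\begin{equation}\label{e_log}
\sum_{j=1}^d(-1)^j(\log\sigma_j+c_j)\,\omega_j\equiv0,\qquad \omega_j=\det\Bigl(\frac{\partial_a\sigma_i}{\sigma_i}\Bigr)_{i\neq j},
\end{equation}
for some constants $c_j$.

Take a polynomial $y^d+c$ whose critical point is periodic with minimal period $m_d$.
All its other cycles are repelling.
By (G1), we can continue (\ref{e_log}), avoiding the zeros of the $\sigma_j$, to points near this polynomial, in such a way that the $d$-th cycle becomes the continuation of the critical one.
In a neighborhood of $y^d+c$, the functions $\log\sigma_j$ with $j<d$ are holomorphic and all $\omega_j$ are meromorphic.
Moreover $\omega_d\not\equiv0$ by (G2).
Then (\ref{e_log}) shows that $\log\sigma_d$ is a single-valued meromorphic function there.
This is impossible, because $\sigma_d$ vanishes at $y^d+c$ without vanishing identically.
\end{proof}

\subsection{Outline of proof of Theorem \ref{main}}\label{SS_outline}

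We first move to a parameter where $p$ still has an active tangency and is related to $d$ saddles with negative eigenvalues.
The sign ensures that their stable manifolds are accumulated from both sides by other stable arcs.
Outside an analytic set $Z$, these saddles are linearizable and their moduli are local coordinates.
Next we find a generically unfolding quadratic tangency outside $Z$.

Along the locus of fewer than $d$ independent quadratic tangencies, at least one of the moduli varies.
So Lemma \ref{L_create} yields one more tangency.
When there are enough of them, we merge them by Lemma \ref{L_merge} and transfer the result back to $p$.

\subsection{Existence of saddles with negative eigenvalues}\label{SS_neg}

Let $p$ and $\tau_0$ be as in Theorem \ref{main}.
Let $F=\varphi_\tau^{2m_0}$, where $m_0$ is the period of $p$.
Both eigenvalues of $F$ at $p$ are positive.

\begin{lemma}\label{L_index}
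There is a parameter $\tau_1$ arbitrarily near $\tau_0$ at which $p$ has both an active homoclinic tangency and a transverse homoclinic point of index $-1$.
\end{lemma}
\begin{proof}
Let $D$ be the multiplicity of the given tangency.
In the chart (F1), its orbit provides an arc $U=\{y=G(x,\tau)\}$ of $W^u(p)$ near a point $(x_0,0)$, and an arc $S=\{x=H(y,\tau)\}$ of $W^s(p)$ near a point $(0,y_0)$.
Both $G$ and $H$ are splitting functions of this tangency.
Consider the system
\begin{equation}\label{e_double}
G(x,\tau)=\beta_k(x,y,\tau),\qquad H(y,\tau)=\alpha_k(x,y,\tau)
\end{equation}
in a small complex bidisc around $(x_0,y_0)$, and let $J$ be its Jacobian determinant in $(x,y)$.
Real solutions are intersections of $F^k(U)$ with $S$.
At such a point the determinant of the two tangent vectors is $J/\partial_y\beta_k$, up to a fixed sign.
So simple real solutions are transverse homoclinic points, and their index is the sign of $J$, up to a fixed sign.

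At $\tau_0$, choose real analytic coordinates with $G=\pm\xi^D$ and $H=\pm\eta^D$.
The system splits into the $D^2$ systems
$$\xi=(\pm\beta_k)^{1/D},\qquad \eta=(\pm\alpha_k)^{1/D},$$
one for each choice of the two roots.
The roots are holomorphic and non-vanishing, and they tend to zero with their derivatives as $k\to\infty$.
So for large $k$ each system has exactly one solution.
In these coordinates $J=\pm D^2(\xi\eta)^{D-1}(1+o(1))\neq0$ at each solution.
A solution is real exactly when both roots are real at real points.
Hence there are $0$, $1$ or $4$ real solutions.
If there are four for some large $k$, then $D$ is even and $J$ takes both signs on them, so we may take $\tau_1=\tau_0$.

Suppose then that there is at most one.
By activity, the semianalytic set
$$\{(x_1,x_2,\tau);\ G(x_1,\tau)=G(x_2,\tau)=0,\ \partial_xG(x_1,\tau)>0>\partial_xG(x_2,\tau)\}$$
accumulates at $(x_0,x_0,\tau_0)$.
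The Curve Selection Lemma \cite{L} gives an arbitrarily short analytic curve $\tau(t)$, $0\leq t\leq t_0$, starting at $\tau_0$, such that for $t>0$ the function $G$ has two simple zeros of opposite indices.
So has $H$.
Fix $k$ so large that (\ref{e_double}) has at least four simple real solutions for $t$ near $t_0$.

For complex $\tau$ near the curve, no solution lies on the boundary of the bidisc, and there are $D^2$ solutions counted with multiplicity.
The product of the values of $J$ at these solutions is holomorphic in $\tau$ and non-zero at $\tau_0$.
Thus all solutions are simple except at finitely many $t\in(0,t_0]$.
The number of real solutions is at most one near $t=0$ and at least four near $t_0$.
It therefore takes different values on the two sides of some $t_1\in(0,t_0)$.
At $\tau_1=\tau(t_1)$ the same is true near one of the finitely many real solutions, which is then an active tangency.
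Since $t_1>0$, there is also a transverse homoclinic point of index $-1$.
\end{proof}

Fix such a $\tau_1$.
For large $k$, the Birkhoff--Smale construction gives a saddle fixed point of $F^k$, related to $p$, whose orbit follows the transverse homoclinic orbit of index $-1$ once.
The passage along that orbit reverses the direction of the $y$-axis, while the iterates near $p$ preserve it.
So the unstable eigenvalue of $F^k$ at this saddle is negative.
The minimal periods of these saddles tend to infinity with $k$.

Choose $d$ of them, $q_1,\dots,q_d$, with distinct minimal periods, and let $F_1,\dots,F_d$ be the corresponding iterates of $F$.
The saddles $p,q_1,\dots,q_d$ are pairwise related, and each has transverse homoclinic points.
Let $\mathcal U$ be a ball around $\tau_1$, so small that these properties, (F1) and (F2) hold throughout $\mathcal U$.
By Proposition \ref{P_moduli} and (F3), there is a set $Z\subset\mathcal U$, the zero set of a non-trivial analytic function, such that at every point of $\mathcal U\setminus Z$:
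\begin{itemize}
\item $|b|\neq1$, and the moduli $\theta_1,\dots,\theta_d$ are local coordinates;
\item each $q_j$ is $C^{2d+4}$ linearizable.
\end{itemize}

\subsection{Existence of a generically unfolding quadratic tangency}

Suppose that $q=q_j$ has a homoclinic tangency of multiplicity $D$ at $\hat\tau\in\mathcal U$ which opens.
Place it on the $x$-axis of the chart (F1), and write its unstable arc as $U=\{y=g(x,\tau);\ x\in I\}$.
Let $\Sigma$ be any arc of $W^s(q)$ which crosses the $y$-axis transversely at a point other than $q$.
For large $k$, the curve $F_j^{-k}(\Sigma)$ contains a graph $S_k=\{y=\epsilon_k(x,\tau)\}$ over $I$.
By (F1), $\epsilon_k$ is holomorphic, non-vanishing and $O(\rho^{-k})$.
Its sign alternates with $k$, because $\gamma<0$.
Put $g_k=g-\epsilon_k$.

\begin{lemma}\label{L_curve}
\begin{enumerate}[\rm (i)]
\item For large $k$, all zeros of $g_k(\cdot,\hat\tau)$ in $I$ are simple.
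For one parity of $k$, which we call admissible, there is at most one.
For the other parity there is at least one.
\item There are $c>0$ and an analytic curve $\tau(t)$, both independent of $\Sigma$, with $\tau(0)=\hat\tau$ and $\tau(t)\notin Z$ for $t>0$, such that the following holds for all large admissible $k$.
The function $g_k$ changes sign at least twice at $\tau(e^{-ck})$, and for some $t_k\in(0,e^{-ck})$ the arcs $U$ and $S_k$ have a tangency at $\tau(t_k)$ which opens and has multiplicity at most $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Write $g(\cdot,\hat\tau)=\pm\xi^D$ and take $D$-th roots as in Lemma \ref{L_index}.
All zeros are simple.
There is one real zero if $D$ is odd.
If $D$ is even, there are none or two according to the sign of $\epsilon_k$.

(ii) Consider the semianalytic set of all $(x_1,x_2,x_3,\tau)$ such that $x_1<x_2<x_3$, $\tau\notin Z$, and the three numbers $g(x_i,\tau)$ are non-zero with alternating signs.
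Since the tangency opens and $Z$ is nowhere dense, this set accumulates at $(x_0,x_0,x_0,\hat\tau)$.
The Curve Selection Lemma gives an analytic curve $(x_1(t),x_2(t),x_3(t),\tau(t))$ which starts at that point and lies in the set for $t>0$.
By analyticity, $|g(x_i(t),\tau(t))|\geq t^C$ for some $C$ and all small $t$.

Put $c=(\log\rho)/(2C)$.
At $t=e^{-ck}$ we have $t^C=\rho^{-k/2}>|\epsilon_k|$, so $g_k$ changes sign at least twice.
Apply Lemma \ref{L_jump} with $m=1$ to the path from $t=e^{-ck}$ to $t=0$.
The resulting $t_k$ is positive by (i).
The multiplicity is at most $D$, because $\partial_x^Dg_k\neq0$ on $I$.
\end{proof}

Step 3 of the next proof follows the idea of Takens \cite{T2}, who compared the heights and the slopes of nearby stable arcs, see also \cite{D}.

\begin{lemma}\label{L_quadratic}
At some parameter in $\mathcal U\setminus Z$, one of $q_1,q_2$ has a generically unfolding quadratic homoclinic tangency.
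\end{lemma}
\begin{proof}
\emph{Step 1: a tangency which opens outside $Z$.}
Take two parameters near $\tau_1$ at which the arcs of the active tangency of $p$ have different numbers of intersections, all transverse.
By (F2), the same holds for nearby arcs of $W^u(q_1)$ and $W^s(q_1)$.
Lemma \ref{L_jump}, applied to the segment between these parameters, gives a homoclinic tangency of $q_1$ which opens.
Lemma \ref{L_curve} then gives one outside $Z$.

Among all homoclinic tangencies of $q_1$ or $q_2$ which open and occur in $\mathcal U\setminus Z$, choose one of least multiplicity $D$.
By symmetry, assume that it belongs to $q_1$.
Let $\hat\tau$ be its parameter.

\emph{Step 2: we may assume that the modulus is irrational.}
Take a small box around $\hat\tau$ in the coordinates $\theta_1,\dots,\theta_d$, disjoint from $Z$.
Fix a large admissible $k$.
Over the box, $g_k\neq0$ on $\partial I$ and $\partial_x^Dg_k\neq0$ on $I$.
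By Lemma \ref{L_curve}, the box contains a point $\tau'$ where $g_k$ changes sign at least twice.
It also contains a point $\tau''$ where $g_k$ has at most one zero, which is simple.
Both conditions are open, so we may take $\theta_1(\tau')$ and $\theta_2(\tau'')$ irrational.
Let $v$ be a point of the box with $\theta_1(v)=\theta_1(\tau')$ and $\theta_2(v)=\theta_2(\tau'')$.

If $g_k$ changes sign at most once at $v$, apply Lemma \ref{L_jump} to the segment from $\tau'$ to $v$.
This gives a tangency of $q_1$ which opens, with $\theta_1$ irrational.
Otherwise use (F2) to replace $U$ and $S_k$ by arcs of $W^u(q_2)$ and $W^s(q_2)$, so close that the conditions at $v$ and $\tau''$ persist.
The segment from $v$ to $\tau''$ then gives a tangency of $q_2$ which opens, with $\theta_2$ irrational.
In both cases the multiplicity is at most $D$, hence equal to $D$.

From now on we use this tangency.
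We denote its saddle by $q$, its parameter again by $\hat\tau$, and the irrational modulus of $q$ at $\hat\tau$ by $\hat\theta$.

\emph{Step 3: $D=2$.}
Take $\tau(t)$ and $c$ from Lemma \ref{L_curve}.
Fix an integer $m$ with $mc>(1+\hat\theta)\log|\gamma(\hat\tau)|$.
By (F3) there is a $C^r$ linearizing chart with $r>m+D$.

We choose $\Sigma$ to be a graph $y=\psi(x,t)$ in this chart with
$$\psi_0=\psi(0,0)\neq0,\qquad \psi_1=\partial_x\psi(0,0)\neq0 .$$
To find one, start from any $\Sigma$.
For large $k$ of the non-admissible parity, $S_k$ crosses $U$ transversely at $\hat\tau$, near the tangency and at a small angle.
Apply the fixed negative iterate which takes $U$ into the $y$-axis.
The image of $S_k$ crosses the $y$-axis transversely with an almost vertical tangent, and is the desired arc.

Along the curve, write $U$ as $y=G(x,t)$ in the linearizing chart.
For the new $\Sigma$, the arc $S_k$ is $y=\gamma^{-k}\psi(\lambda^kx,t)$.
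Let $x_k$ be the abscissa of the tangency at $t_k$ given by Lemma \ref{L_curve}.
By minimality, its multiplicity is exactly $D$.
Thus
\begin{equation}\label{e_jets}
\partial_x^iG(x_k,t_k)=\gamma^{-k}\lambda^{ik}\,\partial_x^i\psi(\lambda^kx_k,t_k),\qquad 0\leq i\leq D-1,
\end{equation}
where, here and below, $\lambda$ and $\gamma$ are evaluated at $t_k$.
Let $x_*(t)$ be the zero of $\partial_x^{D-1}G(\cdot,t)$, and put
$$\mu(t)=G(x_*(t),t),\qquad \nu(t)=\partial_xG(x_*(t),t).$$
These functions are $C^m$ and vanish at $t=0$.
The case $i=D-1$ of (\ref{e_jets}) gives $x_k-x_*(t_k)=O(|\gamma^{-k}\lambda^{(D-1)k}|)$.
The cases $i=0,1$ then give
\begin{equation}\label{e_munu}
\mu(t_k)=\gamma^{-k}(\psi_0+o(1)),\qquad
\nu(t_k)=\gamma^{-k}\lambda^k(\psi_1+o(1)),
\end{equation}
the second formula being valid when $D\geq3$.

Since $0<t_k<e^{-ck}$, the choice of $m$ shows that $\mu$ is not $O(t^m)$.
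By Taylor's formula, $\mu(t)=C_1t^i(1+o(1))$ with $C_1\neq0$ and an integer $1\leq i<m$.
If $D\geq3$, then in the same way $\nu(t)=C_2t^j(1+o(1))$ with $C_2\neq0$ and an integer $j$.
In that case (\ref{e_munu}) yields
$$\frac ji=\lim_{k\to\infty}\frac{\log|\nu(t_k)|}{\log|\mu(t_k)|}=1+\hat\theta ,$$
which contradicts the irrationality of $\hat\theta$.
So $D=2$.

\emph{Step 4: the unfolding is generic.}
Now $x_*(t)$ is the critical point of $G$, so $\mu'(t)=\partial_tG(x_*(t),t)$.
Therefore the $t$-derivative of the splitting function $G-\gamma^{-k}\psi(\lambda^kx,t)$ at $(x_k,t_k)$ equals
$$\mu'(t_k)+O(k|\gamma|^{-k}).$$
On the other hand,
$$|\mu'(t_k)|=(i+o(1))\frac{|\mu(t_k)|}{t_k}\geq\tfrac12|\psi_0|\,e^{ck}|\gamma|^{-k}.$$
So the derivative is non-zero for large $k$, and the quadratic tangency at $\tau(t_k)\notin Z$ unfolds generically.
\end{proof}

\subsection{Proofs of the main results}

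\begin{proof}[Proof of Theorem \ref{main}]
The ball $\mathcal U$ of Subsection \ref{SS_neg} can be taken inside any given neighborhood of $\tau_0$.
All changes of parameter below are so small that they stay in the open set $\mathcal U\setminus Z$.

We claim that for each $n\leq d$ some parameter in $\mathcal U\setminus Z$ has $n$ quadratic tangencies which unfold independently, each homoclinic to one of the $q_j$.
The case $n=1$ is Lemma \ref{L_quadratic}.
Suppose that the claim holds for some $n<d$, and let $\mathcal L$ be the locus.
It has positive dimension, and $d\theta_1,\dots,d\theta_d$ span the cotangent space.
So some $d\theta_j$ is non-zero on the tangent space of $\mathcal L$.
By Lemma \ref{L_transfer}, we can make one of the tangencies homoclinic to $q_j$ while keeping this property.
Lemma \ref{L_create}, applied to $F_j$, then proves the claim for $n+1$.

Take $n=n_1+\dots+n_s$, and use Lemma \ref{L_transfer} to make all $n$ tangencies homoclinic to $q_1$.
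Divide them into groups of sizes $n_1,\dots,n_s$, and apply Lemma \ref{L_merge} repeatedly within each group.
This gives tangencies of orders $n_1,\dots,n_s$ which unfold independently.
A last application of Lemma \ref{L_transfer} makes them homoclinic to $p$.

It remains to prescribe the types.
In the last step, the unstable arc of each tangency is replaced by a subarc of $F_1^m(\Gamma)$, where $\Gamma\subset W^u(p)$ is an arc transverse to $W^s_{\mathrm{loc}}(q_1)$.
The large integer $m$ can be chosen separately for each tangency.
The map $F_1$ preserves the orientation of $W^u(p)$ and reverses that of $W^u(q_1)$.
So replacing $m$ by $m+1$ reverses the orientation of the approximating arc, and hence the index of a cubic tangency.
Thus both types can be obtained.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) This follows from Theorem \ref{main}, Lemma \ref{L_active} and $\dim\mathcal P_d=d$.

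(ii) We use Newhouse's theorem for one-parameter families \cite{N,R}, \cite[Chapter 6]{PT}.
Suppose that a smooth family generically unfolds, at $\mu=0$, a quadratic homoclinic tangency of a saddle with $|\lambda\gamma|\neq1$.
The theorem states that every neighborhood of $0$ contains an interval in which the values with a generically unfolding quadratic homoclinic tangency are dense.

By Theorem \ref{main}, each point of $\mathcal B_d$ is a limit of points of $\mathcal T_1$ with $|b|\neq1$.
Around such a point take a small coordinate box $(\mu,w)$, where $\mu$ is the splitting coefficient.
For each $w$, Newhouse's theorem gives an interval $K_w$ with rational endpoints such that $K_w\times\{w\}\subset\mathcal B_d$.
By Baire's theorem, for some interval $K$ the set $\{w;\ K_w=K\}$ is dense in a non-empty open set.
Since $\mathcal B_d$ is closed, it has interior points in the box.

(iii) Fix $b\neq0$, and suppose first that $d\geq3$.
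Choose a real polynomial $Q$ of the form $P_a$ with a simple real root $r_1$ and a double real root $r_2$.
Consider the H\'enon map with polynomial $R^d(Q(y/R)+s)$, and put $y=RY$ and $\varepsilon=R^{1-d}$.
Its orbits are the solutions of
\begin{equation}\label{e_anti}
Q(Y_i)+s=\varepsilon(Y_{i+1}+bY_{i-1}),\qquad i\in\mathbb Z .
\end{equation}
Let $Y_0$ be near $r_2$, and let $s$ and $\varepsilon$ be small.
By the Implicit Function Theorem in $\ell^\infty$, the equations (\ref{e_anti}) with $i\neq0$ have a unique solution $(Y_i)_{i\neq0}$ uniformly near $r_1$, analytic in $(Y_0,s,\varepsilon)$.
For $\varepsilon>0$, both tails converge to the saddle fixed point near $(r_1,r_1)$.
As $Y_0$ varies, $(Y_0,Y_1)$ traces an arc of its stable manifold, and the image of $(Y_{-1},Y_0)$ traces an arc of its unstable manifold.
A splitting function of these arcs is
$$Q(Y_0)+s-\varepsilon(Y_1+bY_{-1}).$$
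For small $\varepsilon>0$, it has a double zero at some $s=O(\varepsilon)$, where its $s$-derivative is non-zero.
This is a point of $\mathcal T_1$ with the given $b$.

For $d=2$ we use the computer-assisted results of Arai and Ishii \cite[Main Theorem and Section 5]{AI}, which are needed only here.
In our coordinates, the horseshoe locus is $\{a<h(b)\}$, where $h$ is analytic on $b\neq0$ and $h(b)\to-2$ as $b\to0$.
At $a=h(b)$ the entropy is $\log2$, and a stable arc of a fixed point is tangent to an unstable arc of a fixed point.
The tangency is quadratic \cite{BS}.
The two arcs meet in two points for slightly smaller $a$, and are disjoint for slightly larger $a$.
If $b>0$, the tangency is homoclinic, and so $(h(b),b)\in\mathcal B_2$.

If $b<0$, it is heteroclinic.
By \cite{BLS}, the complex stable and unstable manifolds of any two saddles have transverse intersections, and all bounded complex orbits are real when the real map has entropy $\log2$.
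So the two fixed points are related.
Use (F2) to replace one of the arcs by a nearby arc belonging to the other fixed point.
The critical value of the new splitting function is analytic in $a$, and it still changes sign arbitrarily near $h(b)$.
This gives active homoclinic tangencies accumulating at $(h(b),b)$.
\end{proof}

\end{document}
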